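# All but finitely many flag varieties of order at least three are non-defective

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P(V)$ be a flag variety of $\mathrm{SL}_n$ in any equivariant embedding. We prove that every secant variety of $X$ has the expected dimension if $\dim V\ge 15(\dim X+1)^3$. We also prove that, outside three classical families, only finitely many embedded flag varieties are secant defective. In particular, the Baur–Draisma–de Graaf conjecture on Grassmannians has at most finitely many counterexamples. If $\dim V\ge 6(\dim X+1)^4$, identifiability holds in every subgeneric rank.

## 1. Introduction

We work over $\mathbb C$. Let $X\subset \mathbb P(V)$ be irreducible and non-degenerate, and put
$$D=\dim V,\qquad N=\dim X+1 .$$
The variety $X$ is *$h$-defective* if its $h$-th secant variety has dimension less than $\min(hN,D)-1$. It is *non-defective* if it is $h$-defective for no $h$. It is *$h$-identifiable* if a general point of the $h$-th secant variety lies in the span of a unique set of $h$ points of $X$.

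For $1\le k_1\le\dots\le k_r<n$, let $F(k_1,\dots,k_r;n)$ be the variety of flags of vector subspaces of dimensions $k_i$ in $\mathbb C^n$, embedded in $\mathbb P(\bigotimes_i\Lambda^{k_i}\mathbb C^n)$. Its span is $\mathbb P(V)$, where $V$ is the irreducible $\mathrm{SL}_n$-module of highest weight $\sum_i\omega_{k_i}$. Repetitions among the $k_i$ are allowed, so all equivariant embeddings occur. The *order* of this embedded variety is
$$e=\sum_i\min(k_i,n-k_i).$$
Order 1 gives linear spaces. Order 2 gives three classical defective families: the quadratic Veronese varieties, the Grassmannians $\mathrm{Gr}(2,n)$, and $F(1,n-1;n)$.

### Previous results

The main theorem of Barbosa Freire, Casarotti and Massarenti [FCM] gives non-$(h+1)$-defectivity and $h$-identifiability in the range
$$h\le (n/k_l)^{\lfloor\log_2(k_1+\dots+k_l-1)\rfloor},$$
where $l$ is the largest index with $2k_l\le n$. (Their $k_i$ and $n$ are ours minus one.)

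The best general result is due to Blomenhofer and Casarotti [BC1]: an invariant variety in an irreducible representation is not $h$-defective if
$$h\le D/N-N\qquad\text{or}\qquad h\ge D/N+N.$$
This leaves about $2N$ values of $h$ open for each variety, including those that determine the generic rank.

Complete answers were known for special families. These include Veronese varieties [AH], all embeddings of $F(1,2;3)$ [BD], and, recently, $F(1,2;n)$ [BCI]. Baur, Draisma and de Graaf [BDG] conjectured that the only defective $\mathrm{Gr}(k,n)$ with $3\le k\le n/2$ are $\mathrm{Gr}(3,7)$, $\mathrm{Gr}(4,8)$ and $\mathrm{Gr}(3,9)$. See [AOP2, BC1] for partial results.

### New results

**Theorem A.** *Let $X=F(k_1,\dots,k_r;n)$.*

1. *If $D\ge15N^3$, then $X$ is non-defective. In particular its generic rank is $\lceil D/N\rceil$.*
2. *Among all choices of $n,r,k_1,\dots,k_r$ with $e\ge3$, only finitely many give a defective variety.*
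3. *If $D\ge 6N^4$, then $X$ is $h$-identifiable for every $h<D/N$. This hypothesis holds for all but finitely many flag varieties with $e\ge5$.*

Massarenti and Mella [MM, Theorem 1.5] proved that a variety with non-degenerate Gauss map is $h$-identifiable if $(h+1)N\le D$ and it is not $(h+1)$-defective. Smooth non-linear varieties have non-degenerate Gauss map. Hence the non-defective varieties in (1) and (2) are $h$-identifiable for all $h\le D/N-1$.

For example, the variety of complete flags in $\mathbb C^7$ has $D=2^{21}$ and $N=22$. Here [FCM] gives non-defectivity for $h\le6$, and [BC1] leaves $95304\le h\le95347$ open. By Theorem A the variety is non-defective, has generic rank $95326$, and is $h$-identifiable exactly for $h\le95325$.

**Corollary B.** *The following are non-defective:*

1. *all but finitely many $\mathrm{Gr}(k,n)$ with $3\le k\le n/2$, and all those with $16\le k\le n/2$;*
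2. *every product of Grassmannians, in its Segre–Plücker embedding, with $D\ge15N^3$ and at least three factors of dimension at least $2$;*
3. *every Segre variety with $D\ge15N^3$.*

Part (3) proves the conjecture of Abo, Ottaviani and Peterson [AOP1] in that range.

We do not determine the finite exceptional set in Theorem A(2). For $e\ge4$ it lies in the explicit finite set defined by $D<15N^3$. For $e=3$ we do not compute a threshold.

### Method

Three colliding tangent spaces can converge to *any* hyperplane of a fixed space $B$ that contains a fixed subspace $A$. The space $A$ is smaller than the sum of three tangent spaces, and $B$ is larger. If we make many such collisions, an approximate estimate shows that the $A$'s are independent and the $B$'s span $V$. Rado's theorem then provides hyperplanes whose sum has exactly the expected dimension. Order 3 needs larger collisions and a sharper approximate estimate.

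The approximate estimates rest on the stationarity argument of Ådlandsvik [Ad], Nenashev [Ne] and Blomenhofer–Casarotti [BC1, BC2]. Collisions of double points were used for related problems by Galuppi–Mella [GM] and Galuppi–Oneto [GO].

## 2. General translates of subspaces

In Sections 2–4, $G$ is a connected algebraic group and $V$ is an irreducible $G$-module of dimension $D$.

A *list* is a finite sequence $\mathcal L=(U_1,\dots,U_m)$ of subspaces of $V$. Its *size* is $|\mathcal L|=\sum\dim U_i$. We write $\sqcup$ for concatenation and $q\cdot U$ for $q$ copies of $U$. For $g\in G^m$ put
$$\Sigma_{\mathcal L}(g)=\sum_i g_iU_i.$$
We write $\Sigma_{\mathcal L}$ when $g$ is general. The list is *free* if this general sum is direct, and *spanning* if it equals $V$.

For a subspace $U$, define
$$\operatorname{cl}_{\mathcal L}(U)=\{w\in V: w\in U+\Sigma_{\mathcal L}(g)\text{ for all $g$ in some dense open set}\}.$$
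This is a subspace, and it is contained in $U+\Sigma_{\mathcal L}$. It is monotone in $U$, and $\operatorname{cl}_{\mathcal L}(\gamma U)=\gamma\operatorname{cl}_{\mathcal L}(U)$ for $\gamma\in G$. We use three elementary facts.

**(F1)** If $\operatorname{cl}_{\mathcal L}(0)\neq0$, then $\mathcal L$ is spanning. Indeed, $\operatorname{cl}_{\mathcal L}(0)$ is a submodule of $V$.

**(F2)** If $U\subset\widetilde U\subset\operatorname{cl}_{\mathcal L}(U)$, then replacing every copy of $U$ in $\mathcal L\sqcup U$ by $\widetilde U$ does not change the general sum. Indeed, for each copy of $U$ the other entries form $\mathcal L$, so the sum already contains the corresponding translate of $\widetilde U$.

**(F3)** Suppose $U_i'\subset U_i$, the list $(U_i')$ is free, and $\mathcal L=(U_i)$ is not. Then $U_i\cap(U_i'+\Sigma_{\mathcal L})\ne U_i'$ for some $i$. Indeed, a non-trivial relation among the $g_iU_i$ has some component outside $g_iU'_i$. Translating by $g_i^{-1}$ gives the assertion for $\mathcal L$ with its $i$-th entry deleted, and hence for $\mathcal L$.

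**Lemma 1.** *Let $U'\subset U$ with $\dim U/U'\le d$, and suppose $U\cap(U'+\Sigma_{\mathcal L})\neq U'$.*

*(a) By appending fewer than $d$ copies of members of $\mathcal L$, one obtains a list $\mathcal L^+$ with $U\cap\operatorname{cl}_{\mathcal L^+}(U')\ne U'$.*

*(b) Suppose the distinct members of $\mathcal L$ form a chain $F_0\subset\dots\subset F_p$, and each occurs at least $d$ times. Then such an $\mathcal L^+$ can instead be obtained by fewer than $d$ promotions. A promotion either appends $F_0$ or replaces one entry $F_{j-1}$ by $F_j$.*

*Proof.* A *move* means appending one copy of a member in case (a), and one promotion in case (b). The dimension of $(U\cap(U'+\Sigma_{\mathcal L}))/U'$ lies between $1$ and $d$ and does not decrease under moves. Make moves that increase it for as long as possible. After fewer than $d$ moves we reach a list $\mathcal L^+$ for which no move increases it. In case (b), every $F_j$ still occurs; we set $F_{-1}=0$.

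Pad $\mathcal L^+$ with zero subspaces until more than half of its entries are zero. For a rearrangement $\mathcal K$ of the padded list, put
$$I_{\mathcal K}(g)=U\cap(U'+\Sigma_{\mathcal K}(g)).$$
Let $\mathcal K'$ arise from $\mathcal K$ by exchanging a zero and a non-zero entry in case (a), or an entry $F_{j-1}$ and an entry $F_j$ in case (b). The entrywise maximum $\mathcal K''$ of $\mathcal K$ and $\mathcal K'$ is obtained from either of them by one move. For general $g$, the spaces $I_{\mathcal K}(g)$ and $I_{\mathcal K'}(g)$ lie in $I_{\mathcal K''}(g)$, and all three have the same dimension. So they are equal.

These exchanges connect all rearrangements. To see this, label the entries: the permitted transpositions of labels form a connected graph, so they generate the symmetric group.

Hence $I_{\mathcal K}(g)=I_{\mathcal K'}(g)$ for two rearrangements whose non-zero entries occupy disjoint positions. The two sides depend on disjoint sets of the variables $g_i$, so they are constant on a dense open set. This constant subspace strictly contains $U'$ and lies in $U\cap\operatorname{cl}_{\mathcal L^+}(U')$. ∎

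The following estimates are essentially those of [BC1, BC2].

**Lemma 2.** *(a) Suppose $\mathcal L$ has at most $t$ distinct members, all of dimension at most $u$. If $|\mathcal L|>D+tu^2$, then $\mathcal L$ is spanning.*

*(b) Let $\dim U=u\geq 1$. Then $m\cdot U$ is free if $mu\le D-\binom{u-1}2$, and spanning if $mu\ge D+\binom{u-1}2$.*

*Proof.* (a) Delete $u$ copies of each distinct member, or all copies if there are fewer. The remaining list has size greater than $D$, so it is not free. Apply (F3) and Lemma 1(a) with $U'=0$, and then (F1). This gives a spanning sublist of $\mathcal L$.

(b) Put $a_m=\dim (U\cap\Sigma_{m\cdot U})$, so that
$$\dim\Sigma_{(m+1)\cdot U}=\dim\Sigma_{m\cdot U}+u-a_m.$$
The sequence $a_m$ is non-decreasing and eventually equals $u$. If $0<a_m=a_{m+1}$, the proof of Lemma 1 and (F1) show that $m\cdot U$ is spanning, so $a_m=u$. Thus each of the values $1,\dots,u-1$ is taken at most once.

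If $m\cdot U$ is not free, then $a_{m-1}\ge1$. The non-zero increments $u-a_i$ with $i\ge m$ are then distinct and at most $u-2$. Hence $D\le mu-1+\binom{u-1}2$.

If $m\cdot U$ is not spanning, then $a_m<u$. The non-zero $a_i$ with $i<m$ are then distinct and at most $u-2$. Hence $mu-\binom{u-1}2\le D-1$. ∎

The next lemma turns approximate statements into exact ones.

**Lemma 3.** *Let $A\subset B\subset V$, $q\ge1$ and $0\le\alpha\le\dim B/A$. Suppose that $\mathcal R\sqcup q\cdot A$ is free and $\mathcal R\sqcup q\cdot B$ is spanning. Then there are subspaces $A\subset W_i\subset B$ with $\dim W_i/A=\alpha$ such that $\mathcal R\sqcup(W_1,\dots,W_q)$ is free or spanning.*

*Proof.* Fix general translates. Let $\overline V=V/\Sigma_{\mathcal R\sqcup q\cdot A}$ and $d=\dim\overline V$. Let $\overline B_i\subset\overline V$ be the image of the $i$-th translate of $B$.

By generality, $\dim\sum_{i\in I}\overline B_i$ depends only on $|I|$; call it $f(|I|)$. Submodularity of dimension makes $f$ concave. Since $f(0)=0$ and $f(q)=d$, we get $f(t)\ge td/q$.

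We use Rado's theorem in its deficiency form [Ox, §11.2]. Given subspaces $S_1,\dots,S_m$, one can choose vectors $s_j\in S_j$ whose span has dimension
$$\min_{J\subset\{1,\dots,m\}}\Big(\dim\sum_{j\in J}S_j+m-|J|\Big).$$
Apply this with each $\overline B_i$ repeated $\alpha$ times. We obtain $\alpha$ vectors in each $\overline B_i$ whose total span has dimension at least
$$\min_{0\le t\le q}\big(td/q+\alpha(q-t)\big)=\min(d,\alpha q).$$
Choose $W_i$ so that the image of its translate contains the vectors chosen in $\overline B_i$. ∎

## 3. A criterion for non-defectivity

Let $X\subset\mathbb P(V)$ be an irreducible $G$-invariant variety of dimension $N-1$. An *$s$-point limit* is a limit, in $\mathrm{Gr}(sN,V)$, of direct sums of $s$ affine tangent spaces at smooth points of $X$. Translates of $s$-point limits are again $s$-point limits.

By Terracini's lemma, the cone over the $h$-th secant variety has the same dimension as the sum of $h$ general affine tangent spaces. So to prove non-defectivity it suffices to treat $h=\lfloor D/N\rfloor$ and $h=\lceil D/N\rceil$. Semicontinuity also gives:

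**(F4)** If a list of limits has size $hN$ and is free or spanning, then $X$ is not $h$-defective.

Let $T$ be a vector space of dimension $N-1$. Let $\phi$ be a holomorphic map from a neighbourhood of $0\in T$ to $V\setminus\{0\}$ such that $[\phi]$ is a chart at a smooth point of $X$. Define a linear map on the symmetric algebra by
$$\partial:S(T)\to V,\qquad \xi_1\cdots\xi_d\mapsto(\partial_{\xi_1}\cdots\partial_{\xi_d}\phi)(0).$$

**Definition.** A subspace $\Pi\subset T$ is *good* if $\partial$ is injective on $\mathbb C\oplus T\oplus\Pi T\oplus S^3\Pi$, where $\Pi T\subset S^2T$ is the span of the products of elements of $\Pi$ and $T$.

If $\Pi$ is good, we identify this graded space with its image in $V$. Choose a basis $v_1,v_2,\dots$ of $\Pi$, and put $v_0=0$ and $\Pi_j=\langle v_1,\dots,v_j\rangle$. Define $A_j\subset C_j\subset B_j$ by
$$A_j=\mathbb C\oplus T\oplus\Pi_jT,\qquad C_j=A_j\oplus\langle(v_a-v_b)^3:0\le a<b\le j\rangle,\qquad B_j=A_j\oplus S^3\Pi_j .$$
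The displayed cubes are linearly independent, so
$$\dim A_j=(j+1)N-\tbinom{j+1}2,\qquad\dim C_j=(j+1)N,\qquad\dim B_j=(j+1)N+\tbinom{j+1}3.$$
The space $A_0=C_0=B_0$ is the affine tangent space at $[\phi(0)]$.

**Lemma 4.** *The space $C_j$ is a $(j+1)$-point limit. Every $W$ with $A_2\subset W\subset B_2$ and $\dim W=3N$ is a $3$-point limit.*

*Proof.* The first assertion is the collision studied in [GM]; here is a direct proof. By Taylor's formula, the affine tangent space at $[\phi(\xi)]$ is $\partial((\mathbb C\oplus T)\exp\xi)$.

Let $S_t$ be the sum of the tangent spaces at $\xi=tv_0,\dots,tv_j$, and put $E_a=\exp(tv_a)$. Then $S_t$ contains $A_0$ and the images under $\partial$ of
$$t^{-1}\tau(E_a-1)=v_a\tau+O(t)\qquad(\tau\in T)$$
and
$$-12t^{-3}\Big(E_a-E_b-\tfrac t2(v_a-v_b)(E_a+E_b)\Big)=(v_a-v_b)^3+O(t).$$
So $S_t$ contains $(j+1)N$ vectors converging to a basis of $C_j$. Since $\dim S_t\le(j+1)N$, the sum is direct for small $t\ne0$ and converges to $C_j$.

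A general hyperplane of $S^3\Pi_2$ meets the twisted cubic in three distinct points. It is therefore spanned by the cubes of three pairwise non-proportional vectors. After scaling, these vectors are $v_1',v_2',v_1'-v_2'$ for a basis $v_1',v_2'$ of $\Pi_2$. So a general $W$ is a $3$-point limit. The set of limits is closed, so every $W$ is one. ∎

**Theorem 5.** *If $X$ has a good subspace of dimension $2$ and $D\ge15N^3$, then $X$ is non-defective.*

*Proof.* Note that $N\ge3$. Let $h$ be $\lfloor D/N\rfloor$ or $\lceil D/N\rceil$, and write $h=3q+c$ with $0\le c\le2$. Then $q\ge5N^2$ and $|hN-D|<N$. Hence
$$(q+c)(3N-3)\le D+5N-3q\le D-\tbinom{3N-4}2,$$
$$q(3N+1)\ge D-3N+q\ge D+\tbinom{3N}2.$$
By Lemma 2(b), $(q+c)\cdot A_2$ is free and $q\cdot B_2$ is spanning. Since $A_0\subset A_2$, Lemma 3 applies with $\mathcal R=c\cdot A_0$, $A=A_2$, $B=B_2$ and $\alpha=3$. The resulting list has size $hN$, and it consists of limits by Lemma 4. Now apply (F4). ∎

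## 4. Replacing 15 by any positive constant

Call a good subspace $\Pi$ *symmetric* if there are a homomorphism $\mathrm{SL}(\Pi)\to G$ and a linear action of $\mathrm{SL}(\Pi)$ on $T$, extending its action on $\Pi$, for which $\partial$ is equivariant.

**Theorem 6.** *For every $\varepsilon>0$ there is a number $P_0$, depending only on $\varepsilon$, with the following property. If $D\ge\varepsilon N^3$ and $X$ has a symmetric good subspace $\Pi$ of dimension $P\ge P_0$, then $X$ is non-defective.*

*Proof.* By Theorem 5 we may assume $D<15N^3$. Let $h$ be $\lfloor D/N\rfloor$ or $\lceil D/N\rceil$, so that $\varepsilon N^2-1\le h\le15N^2$. Fix an integer $p\ge3$ such that
$$\varepsilon p>4,\qquad \varepsilon\Big(\frac{p(p-1)}{12}-\frac12\Big)>2(p+1).\tag{1}$$
All implied constants depend only on $\varepsilon$ and $p$. We take $P$, and hence $N>P$, sufficiently large.

Let $q=\lfloor h/(2p+2)\rfloor$. Let $\mathcal R$ consist of

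- $q$ copies of $C_p$;
- $N$ copies of each of $C_0,\dots,C_{p-1}$;
- at most two more copies of $C_0$, chosen so that $|\mathcal R|=(h-3q')N$ for an integer $q'$.

Then $q'=h/6+O(N)$. Put $\mathcal M_0=\mathcal R\sqcup q'\cdot A_2$ and $\mathcal M_1=\mathcal R\sqcup q'\cdot B_2$. Their sizes are
$$|\mathcal M_0|=D-h/2+O(N),\qquad|\mathcal M_1|=D+h/6+O(N).\tag{2}$$
By Lemmas 3 and 4 and (F4), it suffices to prove that $\mathcal M_0$ is free and $\mathcal M_1$ is spanning.

Let $(F_j)_{0\le j\le p}$ denote either of the chains $(A_j)$ and $(B_j)$, and put $F_{-1}=0$. The successive quotients have dimension at most $N$ in the first chain and at most $2N$ in the second.

If a list $\mathcal L$ of subspaces of $F_p$ is not free, then $F_p\cap\Sigma_{\mathcal L}\ne0$ by (F3). The least $j$ with $F_j\cap\Sigma_{\mathcal L}\ne0$ then satisfies
$$F_j\cap(F_{j-1}+\Sigma_{\mathcal L})\ne F_{j-1}.\tag{3}$$

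**Step 1.** *Let $\mathcal L$ be a list of subspaces of $F_p$ with at most $p+2$ distinct members, at least $q/2$ copies of $F_p$, and $|\mathcal L|\ge D-ph$. If $F_j\cap\operatorname{cl}_{\mathcal L}(F_{j-1})\ne F_{j-1}$ for some $0\le j\le p$, then $\mathcal L\sqcup F_p$ is spanning.*

For $j=0$ this is (F1). Let $j\ge1$, and choose $w\in F_j\setminus F_{j-1}$ lying in $\operatorname{cl}_{\mathcal L}(F_{j-1})$. After subtracting an element of $F_{j-1}$, we may write
$$w=v_j\tau+v_jQ,\qquad\tau\in T,\quad Q\in S^2\Pi_j .$$
Let $\Gamma\subset\mathrm{SL}(\Pi)$ be the pointwise stabilizer of $\Pi_{j-1}$. It is connected, is transitive on $\Pi\setminus\Pi_{j-1}$, and preserves $F_{j-1}$. Therefore
$$\Gamma w\subset\operatorname{cl}_{\mathcal L}(F_{j-1})\subset\operatorname{cl}_{\mathcal L}(F_p).$$
We claim that $\Gamma w$ spans at least $\beta=\lfloor(P-p)/2\rfloor$ dimensions modulo $F_p$.

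Suppose $Q\ne0$. For each $p<a\le P$, take an element of $\Gamma$ sending $v_j$ to $v_a$. The corresponding translates of $w$ have cubic parts $v_aQ(v_1,\dots,v_{j-1},v_a)$. These are independent modulo $S^3\Pi_p$, which gives the claim.

Suppose $Q=0$. Then $\tau\notin\Pi_{j-1}$. For general $\gamma\in\Gamma$, neither $\gamma v_j$ nor $\gamma\tau$ lies in $\Pi_p$; if $\tau\notin\Pi$, the statement for $\tau$ holds because $\Gamma$ preserves $\Pi$. So the image of $\gamma w$ in $S^2T/\Pi_pT=S^2(T/\Pi_p)$ is a non-zero product of two vectors. If these images span $m$ dimensions, they lie in $S^2M$ for a subspace $M\subset T/\Pi_p$ of dimension at most $2m$. Both factors of a non-zero product in $S^2M$ lie in $M$. Hence $M\supset\Pi/\Pi_p$ and $2m\ge P-p$. The claim follows.

Choose $F_p\subset\widetilde F\subset\operatorname{cl}_{\mathcal L}(F_p)$ with $\dim\widetilde F/F_p=\beta$. By (F2) we may replace every $F_p$ in $\mathcal L\sqcup F_p$ by $\widetilde F$. The new list has at most $p+2$ distinct members, each of dimension $O(N)$, and its size is at least $D-ph+\beta q/2$. Now $h=O(N^2)$, the ratio $q/N^2$ is bounded below by a positive constant, and $\beta\to\infty$ with $P$. So Lemma 2(a) shows that the list is spanning when $P$ is large.

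**Step 2.** *The list $\mathcal A$ obtained from $\mathcal M_0$ by replacing every $C_j$ by $A_j$ is free.*

We have
$$|\mathcal A|=|\mathcal M_0|-q\tbinom{p+1}2+O(N)=D-\Big(\frac p4+\frac12\Big)h+O(N).$$
Suppose $\mathcal A$ is not free. Apply (3) and Lemma 1(b) to the chain $(A_j)$, with $d=N$. After fewer than $N$ promotions, each increasing the size by at most $N$, we obtain a list satisfying the hypotheses of Step 1. Appending $A_p$ makes it spanning. Thus $D\le|\mathcal A|+N^2+O(N)$, which contradicts $\varepsilon p>4$.

**Step 3.** *Put $b=\dim S^3\Pi_p$. Let $\mathcal M$ be either $\mathcal M_0$ or the list obtained from $\mathcal M_1$ by deleting $b$ copies of each distinct member. If $\mathcal M$ is not free, then it becomes spanning after appending at most $b$ copies of its members.*

Each member $U$ of $\mathcal M$ satisfies $A_j\subset U\subset B_j$ for some $j$. The corresponding spaces $A_j$ form a sublist of $\mathcal A$, which is free by Step 2. By (F3) and Lemma 1(a), appending fewer than $b$ copies of members gives a list $\mathcal M^+$ such that, for some $j$, the space $\operatorname{cl}_{\mathcal M^+}(A_j)$ contains a non-zero element of $S^3\Pi_j$.

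Hence $\operatorname{cl}_{\mathcal M^+}(A_p)\cap S^3\Pi_p\neq0$. This intersection is invariant under the stabilizer of $\Pi_p$ in $\mathrm{SL}(\Pi)$, which acts irreducibly on $S^3\Pi_p$. Therefore
$$B_p\subset\operatorname{cl}_{\mathcal M^+}(A_p)\subset\operatorname{cl}_{\mathcal M^+}(C_p).$$
Let $\mathcal B$ be obtained from $\mathcal M^+\sqcup C_p$ by replacing every $C_p$ by $B_p$. By (F2), it suffices to show that $\mathcal B$ is spanning.

Delete $2N$ copies of $B_p$ from $\mathcal B$, and call the result $\mathcal B^-$. Since $q\binom{p+1}3=hp(p-1)/12+O(1)$, (1) and (2) give
$$|\mathcal B^-|\ge D+\Big(\frac{p(p-1)}{12}-\frac12\Big)h-2(p+1)N^2-O(N)>D.$$
So $\mathcal B^-$ is not free. Apply (3), Lemma 1(a) with $d=2N$, and Step 1 to the chain $(B_j)$. They show that $\mathcal B^-$ becomes spanning after appending at most $2N$ subspaces of $B_p$. Hence $\mathcal B$ is spanning.

**Step 4.** If $\mathcal M_0$ were not free, Step 3 would give $D\le|\mathcal M_0|+O(N)$, contradicting (2). So $\mathcal M_0$ is free.

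The list obtained from $\mathcal M_1$ in Step 3 has size greater than $D$ by (2), so it is not free. Step 3 then produces a spanning sublist of $\mathcal M_1$. So $\mathcal M_1$ is spanning. ∎

## 5. Flag varieties

### 5.1 A test for goodness

Call a homogeneous polynomial $\mu$ of degree $d$ on $T$ an *initial form* if, for some $f\in V^*$,
$$f\circ\phi=\mu+(\text{terms of degree}>d).$$
The initial forms of degree $d$ form a vector space.

**Lemma 7.** *Let $\rho_1,\dots,\rho_m:T\to Y$ be linear maps with zero common kernel, where $m\ge3$. Suppose that all coordinates of $\rho_a(\xi)\wedge\rho_b(\xi)$ for $a\ne b$, and of $\rho_1(\xi)\wedge\rho_2(\xi)\wedge\rho_3(\xi)$, are initial forms. If*
$$\dim(\rho_1\Pi+\rho_2\Pi+\rho_3\Pi)=3\dim\Pi,$$
*then $\Pi$ is good.*

*Proof.* The top-degree component of an element of $\ker\partial$ is annihilated by all initial forms of that degree. Since $\partial$ is injective on $\mathbb C\oplus T$, it suffices to show that no non-zero element of $S^3\Pi$ or of $\Pi T$ has this property.

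For $\xi=\sum t_iv_i\in\Pi$, every cubic monomial in the $t_i$ is a coordinate of $\rho_1\xi\wedge\rho_2\xi\wedge\rho_3\xi$ in a suitable basis. This settles $S^3\Pi$.

Suppose $w=\sum_i v_i\tau_i\in\Pi T$ is annihilated by all quadratic initial forms. Then
$$\sum_i(\rho_av_i\wedge\rho_b\tau_i+\rho_a\tau_i\wedge\rho_bv_i)=0\qquad(a\ne b).\tag{4}$$
First let $a,b\le3$. Contract (4) with a functional that equals $1$ on $\rho_av_i$ and vanishes on the other $\rho_av_j$ and on $\rho_b\Pi$. This gives $\rho_b\tau_i\in\rho_a\Pi+\rho_b\Pi$. Using both choices of $a$, we get $\rho_b\tau_i\in\rho_b\Pi$.

Write $\rho_b\tau_i=\sum_jM^b_{ij}\rho_bv_j$. Then (4) says that $M^b=-(M^a)^{\mathsf T}$ for distinct $a,b\le3$. Hence $M^1=M^2=M^3$ is a skew-symmetric matrix $M$. Subtracting $\sum_jM_{ij}v_j$ from each $\tau_i$ does not change $w$, so we may assume $\rho_a\tau_i=0$ for $a\le3$.

For $b>3$, equation (4) with $a=1,2$ now gives $\rho_b\tau_i\in\rho_1\Pi\cap\rho_2\Pi=0$. So every $\tau_i$ is zero, and $w=0$. ∎

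### 5.2 Good subspaces of flag varieties

Let $X=F(k_1,\dots,k_r;n)$ and $G=\mathrm{SL}_n$. For $n=2$, $X$ is a rational normal curve and Theorem A is classical. So assume $n\ge3$. Note that $N\ge n$.

Let $T$ be the space of strictly block lower triangular matrices for the standard flag of this type. Put $\phi(\xi)=(1+\xi)x_0$, where $x_0\in V$ represents the standard flag. Let $\xi^{(i)}$ be the lower left $(n-k_i)\times k_i$ submatrix of $\xi$.

The $i$-th subspace of the flag $[\phi(\xi)]$ is the graph of a matrix of the form $\xi^{(i)}+O(\xi^2)$. Its Plücker coordinates are, up to sign, the minors of that matrix. Hence every product $\mu_1\cdots\mu_r$, with $\mu_i$ a minor of $\xi^{(i)}$ of any size $\ge0$, is an initial form.

The *strips* of $\xi^{(i)}$ are its columns if $k_i\le n/2$, and its rows otherwise. They lie in $Y_i=\mathbb C^{\max(k_i,n-k_i)}$. Together the strips give $e$ linear maps $T\to Y=\bigoplus_iY_i$ with zero common kernel. Up to sign, the non-zero coordinates of a wedge of distinct strips are products of minors as above. So Lemma 7 can be applied with any three strips as $\rho_1,\rho_2,\rho_3$.

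**Lemma 8.** *(a) If $D\ge15N^3$, then $X$ has a good subspace of dimension $2$.*

*(b) If $e=3$ and $n\ge9$, then $X$ has a symmetric good subspace of dimension $P=\lfloor(n-6)/3\rfloor$.*

*Proof.* (a) Take a general $2$-dimensional $\Pi\subset T$, and put
$$s_i=\min\big(k_i,\ n-k_i,\ \lfloor\tfrac12\dim Y_i\rfloor\big)\ge1.$$
Each map $\xi\mapsto\xi^{(i)}$ is surjective. So the images of $\Pi$ under $s_i$ strips of $\xi^{(i)}$ span $2s_i$ dimensions. If $\sum s_i\ge3$, Lemma 7 applies.

Suppose $\sum s_i\le2$, so that $r\le 2$. There are three cases.

- If $n\ge11$, then $e\le2$ and $D\le n^2\le N^2$.
- If $n\le10$ and $r=1$, then $D\le252$.
- If $n\le10$ and $r=2$, then for each $i$ either $\min(k_i,n-k_i)=1$ or $\dim Y_i\le3$. So $\binom n{k_i}\le20$ and $D\le400$.

Each case contradicts $D\ge15N^3\ge405$.

(b) Each $k_i$ is at most $3$ or at least $n-3$. So the indices $4,\dots,n-3$ belong to one diagonal block, and each of the three strips contains the positions with these indices.

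Choose disjoint sets $J_1,J_2,J_3\subset\{4,\dots,n-3\}$ of size $P$. For $t\in\mathbb C^P$, let $\xi(t)\in T$ have the vector $t$ in positions $J_a$ of the $a$-th strip for $a=1,2,3$, and zeros elsewhere. Put $\Pi=\{\xi(t):t\in\mathbb C^P\}$.

Each $\rho_a$ is injective on $\Pi$. Distinct strips of the same matrix $\xi(t)^{(i)}$ have disjoint supports, and strips of different matrices lie in different summands of $Y$. So $\Pi$ is good by Lemma 7.

Let $\gamma\in\mathrm{SL}_P$ act on $\mathbb C^{J_a}$ by $\gamma$ if the $a$-th strip is a column, and by $(\gamma^{\mathsf T})^{-1}$ if it is a row. Let it fix the other basis vectors. The resulting $g\in\mathrm{SL}_n$ is block diagonal and fixes $x_0$. We have $\phi(g\xi g^{-1})=g\phi(\xi)$ and $g\xi(t)g^{-1}=\xi(\gamma t)$. So $\Pi$ is symmetric. ∎

**Lemma 9.** *(a) For each $E$ there is $c_E>0$ such that $D\ge c_En^e$ whenever $e\le E$.*

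*(b) For each integer $d\ge1$ and each $C>0$, only finitely many flag varieties with $e>d$ satisfy $D<CN^d$.*

*Proof.* Weyl's formula for the highest weight $\lambda$ is
$$D=\prod_{i<j}\Big(1+\frac{\lambda_i-\lambda_j}{j-i}\Big).$$
All factors are at least $1$, and omitting some of the $k_i$ cannot increase $D$.

(a) We may assume $n>2E$. Normalize $\lambda$ so that $\lambda_j=0$ for $E<j\le n-E$. Then $\sum|\lambda_i|=e$. For each of the remaining indices $i$, the factors pairing $i$ with $E<j\le n-E$ telescope. Their product is at least $n^{|\lambda_i|}$ times a positive constant depending only on $E$. Multiplying over $i$ gives the claim.

(b) For fixed $n$, we have $N\le n^2$ and $D\ge1+r/(n-1)$, so there are finitely many such varieties. It remains to bound $n$. Put $\kappa=\max_i\min(k_i,n-k_i)$.

If $\kappa>2d$, then $D\ge\binom n{2d+1}$ and $N^d\le n^{2d}$, so $n$ is bounded.

If $\kappa\le2d$, then $N\le4dn$, because matrices in $T$ are supported in the first $\kappa$ columns and the last $\kappa$ rows. Omitting some of the $k_i$ brings the order into the interval $[d+1,3d]$. So $D\ge c_{3d}n^{d+1}$ by (a), and again $n$ is bounded. ∎

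### 5.3 Proof of Theorem A(1) and (2)

Part (1) follows from Lemma 8(a) and Theorem 5. By Lemma 9(b), it covers all but finitely many flag varieties with $e\ge4$.

If $e=3$, then $N\le3n$. So Lemma 9(a) gives $D\ge\varepsilon N^3$ for an absolute constant $\varepsilon>0$. By Lemma 8(b) and Theorem 6, $X$ is non-defective once $n$ is large. For each $n$ there are only finitely many flag varieties of order $3$. ∎

### 5.4 Proof of Theorem A(3)

The finiteness assertion is Lemma 9(b). Assume $D\ge6N^4$. Then $D\ge15N^3$, so $X$ is non-defective and has a good subspace of dimension $2$. By the theorem of [MM] quoted in the introduction, we need only treat the largest integer $h<D/N$. We use two known results.

- A flag variety of $\mathrm{SL}_n$ whose dual variety is not a hypersurface is a linear space, or a Plücker-embedded $\mathrm{Gr}(2,n)\cong\mathrm{Gr}(n-2,n)$ with $n$ odd [KM]. These have $D\le N^2$. So for our $X$, a general hyperplane section singular at $x=[\phi(0)]$ has non-degenerate Hessian there.
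- Suppose a general hyperplane tangent at $h$ general points cuts a section whose singularities at those points are isolated. Then $X$ is $h$-identifiable ([CC, Theorem 1.4] with Terracini's lemma; see also [CM, Proposition 14]).

Write $h=3q+c$ with $1\le c\le3$. Then $q\ge2N^3-1$, and
$$(q+c)(3N-3)\le D+6N-3q\le D-\tbinom{3N-4}2,$$
$$q(3N+1)\ge D-4N+q\ge D+\tbinom{3N}2.$$
By Lemma 2(b), $c\cdot A_0\sqcup q\cdot A_2$ is free and $q\cdot B_2$ is spanning.

Take general hyperplanes $W_i$ of $B_2$ containing $A_2$. Let $S$ be the sum of general translates of the members of $c\cdot A_0\sqcup(W_1,\dots,W_q)$, and let $g_i$ be the element translating $W_i$. We normalize so that the first $A_0$ is not moved. By Lemma 3, the sum $S$ is direct, of dimension $hN<D$.

Since $S\ne V$, it does not contain all the $g_iB_2$. By symmetry and generality it contains none of them. So some $f\in S^\perp$ is non-zero on every $g_iB_2$, and then $g_iW_i=g_iB_2\cap\ker f$.

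Keep the translates fixed. Put
$$\mathcal L=(c-1)\cdot A_0\sqcup q\cdot A_2,\qquad H=(A_0+\Sigma_{\mathcal L})^\perp\subset V^*.$$
A general $f\in H$ defines hyperplanes $W_i(f)$ by $g_iW_i(f)=g_iB_2\cap\ker f$. By the previous paragraph and openness, the corresponding sum $S(f)$ is direct.

Let $Z=\partial(\mathbb C\oplus T\oplus S^2T)$, so that $\dim Z\le N^2$. If $Z\cap\Sigma_{\mathcal L}\ne0$, then Lemma 1(a) and (F1) give
$$D\le|\mathcal L|+3N^3<D-3q+3N^3,$$
which is false. Hence $Z\cap\Sigma_{\mathcal L}=0$, and $H\to(Z/A_0)^*$ is surjective. A general $f\in H$ therefore also has non-degenerate Hessian at $x$.

By Lemma 4, $S(f)$ is a limit of direct sums of $h$ tangent spaces, the first taken at $x$. So $f$ is a limit of linear forms vanishing on such sums. Thus there are $h$ points with independent tangent spaces, and a hyperplane tangent at all of them, with non-degenerate Hessian at the first point.

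The pairs consisting of $h$ points with independent tangent spaces and a linear form vanishing on these spaces form a vector bundle over an irreducible base. By openness and symmetry, a general pair has non-degenerate Hessian at all $h$ points. These singularities are isolated, so $X$ is $h$-identifiable. ∎

### 5.5 Proof of Corollary B

(1) The first assertion is a case of Theorem A(2). For the second, consider the ratio $\binom{k+l}k/(kl+1)^3$ for $k,l\ge16$. It increases with $l$, because $1+k/(l+1)>(1+1/l)^3$, and likewise with $k$. At $k=l=16$ it equals $601080390/257^3>15$. So Theorem A(1) applies.

(2) The ambient space is irreducible under the product of the special linear groups. Use the product of the standard matrix charts, and define strips as in §5.2. Choose one strip from each of three factors of dimension at least $2$. By Lemma 7, a general $2$-dimensional subspace is good, so Theorem 5 applies.

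(3) Suppose $a$ factors have dimension at least $2$ and $b$ factors are lines. If $a+\lfloor b/2\rfloor\le2$, then
$$D\le N^a2^b\le\max(2N^2,8N,32)<15N^3,$$
contrary to the hypothesis. So the factors can be split into three groups, each of total dimension at least $2$.

This gives $T=T_1\oplus T_2\oplus T_3$ in the standard chart. Products of coordinates from distinct groups are initial forms. Lemma 7, applied to the three projections $T\to T_i\subset T$, shows that a general $2$-dimensional subspace is good. Now apply Theorem 5. ∎

## References

- [Ad] B. Ådlandsvik, *Varieties with an extremal number of degenerate higher secant varieties*, J. Reine Angew. Math. 392 (1988).
- [AH] J. Alexander, A. Hirschowitz, *Polynomial interpolation in several variables*, J. Algebraic Geom. 4 (1995).
- [AOP1] H. Abo, G. Ottaviani, C. Peterson, *Induction for secant varieties of Segre varieties*, Trans. Amer. Math. Soc. 361 (2009).
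- [AOP2] H. Abo, G. Ottaviani, C. Peterson, *Non-defectivity of Grassmannians of planes*, J. Algebraic Geom. 21 (2012).
- [BC1] A. Taveira Blomenhofer, A. Casarotti, *Nondefectivity of invariant secant varieties*, arXiv:2312.12335.
- [BC2] A. Blomenhofer, A. Casarotti, *On defectivity of joins, reducible secants and Fröberg's conjecture*, arXiv:2509.10443.
- [BCI] A. Bernardi, S. Canino, V. A. Isoldi, *Secant varieties of flag varieties via Schur apolarity*, arXiv:2609.09301.
- [BD] K. Baur, J. Draisma, *Secant dimensions of low-dimensional homogeneous varieties*, arXiv:0707.1605.
- [BDG] K. Baur, J. Draisma, W. de Graaf, *Secant dimensions of minimal orbits: computations and conjectures*, Experiment. Math. 16 (2007).
- [CC] L. Chiantini, C. Ciliberto, *Weakly defective varieties*, Trans. Amer. Math. Soc. 354 (2002).
- [CM] A. Casarotti, M. Mella, *From non defectivity to identifiability*, arXiv:1911.00780.
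- [FCM] A. Barbosa Freire, A. Casarotti, A. Massarenti, *On secant dimensions and identifiability of flag varieties*, arXiv:1912.00788.
- [GM] F. Galuppi, M. Mella, *Identifiability of homogeneous polynomials and Cremona transformations*, arXiv:1606.06895.
- [GO] F. Galuppi, A. Oneto, *Secant non-defectivity via collisions of fat points*, arXiv:2104.02522.
- [KM] F. Knop, G. Menzel, *Duale Varietäten von Fahnenvarietäten*, Comment. Math. Helv. 62 (1987).
- [MM] A. Massarenti, M. Mella, *Bronowski's conjecture and the identifiability of projective varieties*, arXiv:2210.13524.
- [Ne] G. Nenashev, *A note on Fröberg's conjecture for forms of equal degrees*, C. R. Math. Acad. Sci. Paris 355 (2017).
- [Ox] J. Oxley, *Matroid Theory*, 2nd ed., Oxford University Press, 2011.
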